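# Bond percolation on isoradial graphs: Universality near the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that canonical bond percolation on isoradial graphs is universal near its critical point, and we compute the constants that relate one graph to another. The basis is an exact identity: the pivotal probability of an edge $e$, multiplied by $1-p_e+p_e^2$, is asymptotically independent of $e$. For all isoradial graphs with the bounded-angles and square-grid properties, including Penrose graphs, the percolation probability, mean cluster size and correlation length are comparable to those of the square lattice. For periodic graphs, the near-critical crossing probabilities and the percolation probability are asymptotically *equal* to those of the square lattice, after an explicit change of parameter. We also determine the tangent hyperplane to the critical surface at every isoradial point.

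## 1 Introduction

The scaling hypothesis predicts more than the equality of critical exponents. Near their critical points, any two planar lattices should have the same scaling functions, once the distance from criticality and the order parameter have been multiplied by lattice-dependent constants. These constants are called metric factors [19]. For the Ising model they can be extracted from the exact solution [22]. For percolation they have been estimated by simulation [11].

We prove this form of universality for percolation on periodic isoradial graphs, and find the metric factors. A plane graph is *isoradial* if each face is inscribed in a unit circle whose centre lies inside the face. If the edge $e$ subtends the angle $\theta_e$ at the centres of its two faces, its canonical probability is given by
$$\frac{p_e}{1-p_e}=\frac{\sin(\frac13[\pi-\theta_e])}{\sin(\frac13\theta_e)}. \tag{1.1}$$

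Grimmett and Manolescu [9] showed that these weights are critical on a large class $\mathcal G$ of isoradial graphs, and that the one-arm and alternating-arm exponents are constant on $\mathcal G$. They left open what happens away from criticality, including the universality of the exponents $\beta$ and $\gamma$. Their earlier paper [8] treats those exponents for lattices symmetric enough for Kesten's theory [14].

We settle this question for all of $\mathcal G$, and go on from exponents to amplitudes. The governing quantity is
$$\kappa_e:=1-p_e+p_e^2=\tfrac{3\sqrt3}{2}\Bigl|\frac{dp_e}{d\theta_e}\Bigr|. \tag{1.2}$$
If each $p_e$ is changed by a small amount $z_e$, the large-scale behaviour depends only on the density of $z_e/\kappa_e$ per unit area. For example, the percolation probabilities of the triangular, hexagonal and square lattices satisfy, as $t\downarrow0$,
$$\theta_\triangle(p_c^\triangle+t)\sim\theta_{\rm hex}(p_c^{\rm hex}+t)\sim\theta_\square(\tfrac12+\mu t),\qquad \mu=\frac{\sqrt3}{2(1-p+p^2)}=1.1198\ldots, \tag{1.3}$$
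where $p=2\sin(\pi/18)$ and $\sim$ means that the ratio tends to $1$.

The closest earlier results are these. At criticality, Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara [3] proved universality of the large-scale geometry for rectangular isoradial lattices. Hansen and Manolescu [10] extended this to periodic isoradial graphs, and we use their theorem. Garban, Pete and Schramm [5, 6] constructed the near-critical scaling limit of site percolation on the triangular lattice. The preprint [17] compares Voronoi percolation with that limit, taking Cardy's formula as an input. In these near-critical results each model is normalised by its own pivotal probability, so the metric factor remains undetermined.

The star–triangle transformation is not available off criticality. We therefore expand about the critical measure, so that each coefficient involves only finitely many marked edges. A marked edge acts on distant events through a single number, its *amplitude*. Ratios of amplitudes are invariant under star–triangle transformations, in the manner of Baxter's $Z$-invariance [1]. They are then fixed by a sum rule, obtained by varying the angle of one track.

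Two limitations should be noted. The asymptotic equality between different graphs is proved for periodic graphs only, since it rests on [10]. Nothing is proved about critical points that are not isoradial. Conformal invariance is not used. If the convergence to $\mathrm{CLE}_6$ announced in [16] is granted, our comparison carries the values $\beta=5/36$, $\gamma=43/18$, $\nu=4/3$ from the square lattice to all of $\mathcal G$.

Section 2 fixes notation and lists the results we quote, and Section 3 states the theorems. Amplitudes are constructed in Section 4 and computed in Section 5. The expansion is the subject of Section 6. It is applied to exponents in Section 7, and to scaling limits in Section 8.

## 2 Isoradiality and near-critical percolation

### 2.1 Isoradial graphs

Joining each face-centre of an isoradial graph $G=(V,E)$ to the vertices of its face gives a tiling by unit rhombi, one for each edge. We identify an edge with its rhombus, and write $x_e$ for its midpoint.

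A *track* is a doubly infinite chain of rhombi glued along parallel sides. Its two *borders* are the paths formed by the remaining sides. A *stretch* is a finite set of consecutive rhombi of a track. The primal edges of a stretch form a path, and so do its dual edges.

As in [9], $\mathcal G(\epsilon,I)$ is the class of isoradial graphs with the following two properties.

- *Bounded angles:* $\theta_e\in[\epsilon,\pi-\epsilon]$ for all $e$.
- *Square grid:* there are two $\mathbb Z$-indexed families of disjoint tracks. Each family is crossed in order by every track outside it. Along these tracks, fewer than $I$ intersections lie between consecutive grid points.

The union of these classes is $\mathcal G$. It is closed under duality. It contains the isoradial square lattices with bounded angles, whose tracks we call rows and columns. It also contains every *periodic* graph, meaning one whose embedding is invariant under two independent translations. We write $\square$ for $\sqrt2\,\mathbb Z^2$.

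Constants $c,C>0$, and those implicit in $\asymp$, depend only on $\epsilon$ and $I$ unless stated otherwise. They may change from line to line.

### 2.2 Perturbations

Let $\mathbb P$ and $\mathbb E$ refer to the canonical measure (1.1). For $z=(z_e)$, let $\mathbb P^z$ have edge-probabilities $p_e+z_e$. We write $\mathbb P^t$ when $z\equiv t$.

A *quad* is a polygon with two marked disjoint boundary arcs. It is *crossed* if an open path within it joins these arcs. Let $B(x,r)$ be the Euclidean disc and $\Lambda_r=[-r,r]^2$.

Fix a large constant $r_0$. For $k=1,4$, let $\pi_k(r,R)$ be the probability on $\square$ that the annulus with radii $r\vee r_0$ and $R$ is crossed by one open arm, respectively four alternating arms. It is taken to be $1$ if $R\le2(r\vee r_0)$. Put
$$\pi_k(R)=\pi_k(1,R),\qquad N(R)=R^2\pi_4(R),\qquad L(t)=\min\{n\in\mathbb N: tN(n)\ge1\}.$$

### 2.3 Known results

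Let $G\in\mathcal G(\epsilon,I)$.

**(K1)** The measure $\mathbb P$ and its dual have the box-crossing property: every rectangle of aspect-ratio $2$ and side at least $3$ is crossed the long way with probability at least $\delta(\epsilon,I)>0$ [9, Thm 3.1].

**(K2)** The one-arm and four-arm probabilities of any annulus of $G$ with radii $r,R$ are $\asymp\pi_1(r,R)$ and $\asymp\pi_4(r,R)$ [9, Props 8.1, 8.2].

**(K3)** At the cost of a constant factor, the four arms may be required to end in prescribed separated arcs, in such a way that box-crossings can prolong them [9, Thm 8.6].

**(K4)** We have $\pi_k(r,R)\asymp\pi_k(r,s)\pi_k(s,R)$ for $r\le s\le R$, and $\pi_1(r,R)\ge c(r/R)^{1/2}$. Moreover
$$c(r/R)^{2-c}\le\pi_4(r,R)\le C(r/R)^{1+c}.$$
See [14, 15] and [20, App. B]. In particular, $N(r)/N(R)\le C(r/R)^c$ for $r\le R$.

**(K5)** Let $Q$ be a quad, and let a product measure and its dual have the box-crossing property at scales up to $\rho$. Moving the sides of $\rho Q$ by at most $\eta\rho$ changes its crossing event with probability $o_\eta(1)$. This is uniform given $Q$ and the box-crossing constant, provided $\eta\rho$ is large [20, Lemma A.1].

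**(K6)** Two periodic isoradial graphs, scaled by $1/L$, may be coupled so that the following holds with probability tending to $1$. Every macroscopic oriented interface loop of one is within $o(1)$ of such a loop of the other, in the uniform distance up to reparametrisation [10, Thm 1.1].

## 3 Main results

The following identity underlies everything else.

**Theorem 3.1 (Pivotal amplitudes).** *Let $G\in\mathcal G(\epsilon,I)$ and $1\le r\le R$. If $e,e'$ are edges in $B(x,r)$, and $Q$ is a quad containing $B(x,R)$, then*
$$\bigl|\kappa_e\,\mathbb P(e\text{ is pivotal for }Q)-\kappa_{e'}\,\mathbb P(e'\text{ is pivotal for }Q)\bigr|\le C(r/R)^c\pi_4(R).$$

Both terms are of order $\pi_4(R)$ when $Q$ is a square of side $4R$ centred at $x$. Next, let $C_v$ be the open cluster of $v$.

**Theorem 3.2 (Exponents).** *There exists $t_0(\epsilon,I)>0$ such that, for $G\in\mathcal G(\epsilon,I)$, $v\in V$, $0<t\le t_0$ and $L=L(t)$:*

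(a) $\mathbb P^t(v\leftrightarrow\infty)\asymp\pi_1(L)$;

(b) $\mathbb E^{\pm t}(|C_v|;\,|C_v|<\infty)\asymp L^2\pi_1(L)^2$;

(c) $c\,\pi_1(L)e^{-Cn/L}\le\mathbb P^{\pm t}(n\le\operatorname{rad}(C_v)<\infty)\le C\pi_1(L)e^{-cn/L}$ *for $n\ge L$.*

The right sides do not depend on $G$. Hence, if $\beta$, $\gamma$ or $\nu$ exists for one graph of $\mathcal G$, it exists for all of them and has the same value.

The *charge* of a perturbation $z$ at scale $L$ is the signed measure
$$m_L[z]=\pi_4(L)\sum_e\frac{z_e}{\kappa_e}\,\delta_{x_e/L}.$$

**Theorem 3.3 (Scaling limits).** *Let $L\to\infty$. Let $z=z_L$ and $z'=z'_L$ be perturbations on graphs $G$ and $G'$. Suppose that $|z_e|,|z'_e|\le\lambda/N(L)$ for a constant $\lambda$, and that $m_L[z]-m_L[z']\to0$ vaguely. Assume either that*

(a) *$G=G'\in\mathcal G(\epsilon,I)$, where the graph may vary with $L$; or*

(b) *$G$ and $G'$ are fixed periodic isoradial graphs.*

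*Then, for any quads $Q_1,\dots,Q_n$,*
$$\mathbb P^z_G(\text{all }LQ_i\text{ are crossed})-\mathbb P^{z'}_{G'}(\text{all }LQ_i\text{ are crossed})\to0.$$

For periodic $G$, with a fundamental domain of area $A$ and edge-set $E_0$, define
$$\mu_G=\frac3{4A}\sum_{e\in E_0}\frac1{1-p_e+p_e^2}.$$
Then $\mu_\square=1$, and Theorem 3.3(b) identifies $\mathbb P^t_G$ with $\mathbb P_\square^{\mu_Gt}$ at the scale of the correlation length. The second metric factor turns out to equal $1$.

**Theorem 3.4 (Percolation probability).** *For every periodic isoradial graph $G$ and every vertex $v$,*
$$\lim_{t\downarrow0}\frac{\mathbb P^t_G(v\leftrightarrow\infty)}{\theta_\square(\frac12+\mu_Gt)}=1.$$

This contains (1.3), since every rhombus of the triangular and hexagonal lattices has area $\sqrt3/2$.

**Corollary 3.5 (Critical surface).** *Let $G\in\mathcal G(\epsilon,I)$ and $\zeta>0$, and partition $E$ into cells of diameter at most $r$. There exists $t_1(\epsilon,I,\zeta,r)>0$ such that the following holds whenever $|z_e|\le t\le t_1$ for all $e$.*

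- *If $\sum z_e/\kappa_e\ge\zeta t$ on every cell, then $\mathbb P^z$ has an infinite cluster.*
- *If $\sum z_e/\kappa_e\le-\zeta t$ on every cell, then cluster radii have exponential tails.*

Thus, among periodic weights on a periodic graph, the critical surface is tangent at each isoradial point to the hyperplane
$$\sum_{e\in E_0}\frac{z_e}{1-p_e+p_e^2}=0.$$

*Proof.* Consider the first case; the second is its dual. Let $z'_e/\kappa_e$ be the average of $z/\kappa$ over the cell of $e$. Then $\zeta't\le z'_e\le\frac43t$, with $\zeta'=\zeta'(\epsilon,\zeta,r)>0$.

By Proposition 7.1 below, for large $K$ every rectangle of aspect-ratio $2$ at scale $KL(t)$ is crossed with $\mathbb P^{z'}$-probability close to $1$. The charges of $z$ and $z'$ differ by $o(1)$ as $t\to0$, uniformly over translates of $G$. By Theorem 3.3(a), the same crossing estimate holds under $\mathbb P^z$ for small $t$. The usual block argument completes the proof. ∎

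## 4 Amplitudes

### 4.1 Interfaces

Each rhombus contains two arcs, which separate its open (or dual-open) diagonal from the other two corners. The arcs join up into *interfaces*, each with an open side and a dual side. Following an interface reveals the rhombi that it visits.

The next lemma contains the two standard steps of arm separation; compare [5, §3], [14] and [15]. It holds for any product measure which, with its dual, has the box-crossing property at the scales concerned. All lengths in it are assumed to exceed a large constant.

**Lemma 4.1.** (a) *An interface $\Gamma$ is followed from distance $\ell$ of a circle, of radius at least $\ell$, until it first hits the circle, at $y$. Suppose all other revealed edges are at distance at least $\ell$ from the circle. With conditional probability at least $1-C\eta^c$, no other interface coming from distance $\ell$ on the same side first hits the circle within $\eta\ell$ of $y$.*

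(b) *Let $R/16\le R'\le R/2$. Four interfaces have been followed inwards to $\partial B(x,R)$, and four outwards to $\partial B(x,R')$. Their tips are $d$-separated and $d'$-separated, respectively. In each family, suppose that neighbouring interfaces are joined by open and dual-open connections in alternation. Then the two families continue into one another with conditional probability at least $c(dd'/R^2)^C$.*

*Proof.* Resample the revealed edges independently. A path that is open in the resampled configuration is truly open until it first meets a revealed interface, since such an interface cuts every revealed closed edge. The same holds for dual paths.

(a) With probability at least $1-C\eta^c$, the annulus about $y$ with radii $\eta\ell$ and $\ell/2$ contains circuits of both colours. An arc of the open circuit joins the open side of $\Gamma$ to the circle. An arc of the dual circuit does the same on the other side. These two arcs block all other interfaces.

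(b) Near the $i$th outer tip, take a corridor of width $d/20$ that leaves the disc between tips $i$ and $i+1$ and passes around tip $i$. Consider a crossing of this corridor, in the colour of the region between interfaces $i$ and $i+1$. It must run into one of these two interfaces, on the side of its own colour.

Do the same at the inner tips. Join the corridors in pairs by four disjoint chains of $O(\log(R^2/dd'))$ rectangles of bounded aspect-ratio. The four required crossings exist with the stated probability, and they force the interfaces to join up. ∎

### 4.2 A ratio limit theorem

For a finite edge-set $J$, let $\partial_Jf=f(\omega^J)-f(\omega_J)$, where $J$ is forced open in $\omega^J$ and closed in $\omega_J$. Let $r_J\ge1$ be the radius of a disc containing $J$.

Call $f$ *external* to a disc if $|f|\le1$, and $f$ depends on the edges in the disc only through the connections they create between endpoints of the other edges. Suppose $f$ is external to a disc, and an annulus in this disc surrounds $J$. Then $\partial_Jf\ne0$ requires four alternating arms across the annulus.

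There is a one-arm analogue. A *source* $J$ is a vertex, or a connected set of edges forced open. A *one-arm observable* $h(J)$ of a disc is defined like an external function. It may also depend on which outer vertices are connected to $J$, and it must vanish if there are none.

The following proposition is a form of the coupling theorems of [5] and [13]. We prove it by a switching argument.

**Proposition 4.2.** *Let $J,J'\subset B(x,r)$ and $r\le R\le R'$. If $f$ and $f'$ are external to $B(x,R)$ and $B(x,R')$ respectively, then*
$$\bigl|\mathbb E\partial_Jf\;\mathbb E\partial_{J'}f'-\mathbb E\partial_Jf'\;\mathbb E\partial_{J'}f\bigr|\le C(r/R)^c\,\pi_4(r_J,R)\,\pi_4(r_{J'},R'). \tag{4.1}$$
*The same holds for one-arm observables, with $h(J)$ in place of $\partial_Jf$ and $\pi_1$ in place of $\pi_4$.*

*Proof.* Denote the product of arm probabilities in (4.1) by $\Pi$. By (K4), it is unchanged up to constants if $R$ and $R'$ are interchanged. We may assume that $r$ and $R/r$ are large.

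*Good blocks.* Between radii $2r$ and $R/2$, place $2n$ concentric annuli of modulus $M$, separated by gaps of modulus $2$. Call these annuli *blocks*, and take $n$ maximal.

A block is *good* if four interfaces cross it, each neighbouring pair passes through a common rhombus, and their tips on each boundary circle are separated by $\eta$ times its radius. These four interfaces then contain a closed curve around the block that no other interface can cross. So goodness is determined by the rhombi that they visit.

A block is *bad* if it has four arms and is not good. Suppose there are four arms and no fifth edge-disjoint arm. Then exactly four interfaces cross. By Menger's theorem each crossing cluster has a cut-edge, and both of its bounding interfaces visit this edge.

By Reimer's inequality, a fifth arm has probability at most $CM^{-c}$ times $\pi_4$ of the block. The expected number of interfaces crossing half of the block is bounded, so Lemma 4.1(a) bounds the probability of close tips by $C\eta^c$. Hence, for any $\delta_1>0$, we can fix $M$ and then $\eta$ so that
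$$\mathbb P(\text{the block is bad})\le\delta_1\,\pi_4(\text{block}). \tag{4.2}$$

*Factorisation.* The *data* of a good block are its four interfaces. The data of any other block are all its edge-states. Given the data, the unrevealed edges have their original law.

The inside of a good block influences the outside through a single bit, namely the way in which the four interfaces are paired inside. Between two good blocks, this bit is either transmitted or forgotten. For consecutive good blocks with data $X,Y$, the conditional probability $k(X,Y)$ of transmission lies in $[c_1,1]$ by Lemma 4.1(b). Here $c_1=c_1(M,\eta)>0$.

*Switching.* Take independent configurations $\omega,\omega'$, and group the blocks into $n$ consecutive pairs. Let $\mathcal I$ be the set of pairs whose two blocks are good in both configurations, and let $m=|\mathcal I|$. Cutting at the gap inside each such pair divides the blocks into $m+1$ segments.

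Interchanging the data of $\omega$ and $\omega'$ on any segment preserves their joint law, and preserves $\mathcal I$. Let $s\in\{\pm\}^{m+1}$ record which segments are interchanged. By the factorisation, the conditional expectation of
$$\partial_Jf(\omega)\,\partial_{J'}f'(\omega')-\partial_Jf'(\omega)\,\partial_{J'}f(\omega')$$
given the data has the form
$$U_{s_0}\,V\prod_{l=1}^mK_l(s_{l-1}s_l)\,\bigl(W_{s_m}-W_{-s_m}\bigr).$$
Here $U_\pm\ge0$ comes from the innermost segment, $W_\pm$ from the outermost, and $V\ge0$ from the others. At the $l$th cut,
$$K_l(+)=k(X,Y)k(X',Y'),\qquad K_l(-)=k(X,Y')k(X',Y).$$

The sum of this expression over $s$ equals
$$(U_+-U_-)\,V\prod_l\bigl(K_l(+)-K_l(-)\bigr)\,(W_+-W_-).$$
Moreover $|K_l(+)-K_l(-)|\le(1-c_1^2)(K_l(+)+K_l(-))$. Comparing with the same computation in which all signs are positive, we bound the left side of (4.1) by
$$\mathbb E\Bigl[(1-c_1^2)^{m}\bigl(|\partial_Jf(\omega)\,\partial_{J'}f'(\omega')|+|\partial_Jf'(\omega)\,\partial_{J'}f(\omega')|\bigr)\Bigr].$$

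The event $m\ge n/2$ contributes at most $C(1-c_1^2)^{n/2}\Pi$. If $m<n/2$ and the integrand is non-zero, then at least $n/2$ blocks are bad. By (4.2), independence and (K4), this event contributes at most $C(M)\,C_2^n\delta_1^{n/2}\Pi$, where $C_2$ does not depend on $M$ or $\eta$. Choosing $\delta_1$ small proves (4.1).

*One arm.* Call a block good if it contains an open circuit around $x$. In the first block of a pair, reveal the innermost such circuit. In the second, reveal the outermost. The bit now records whether the source is joined to the circuit, and $k\ge c_1$ by (K1). The analogue of (4.2) follows from the Harris–FKG inequality. The rest of the argument is unchanged. ∎

### 4.3 Definition of amplitudes

Let $J(x)$ be the set of edges in $B(x,r_0)$. By (K1)–(K3),
$$\mathbb E\,\partial_{J(x)}f\ge c\,\pi_4(R) \tag{4.3}$$
in each of the following two cases.

1. The function $f$ indicates the crossing of a square of side $\asymp R$, with $x$ in its central part.
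2. The function $f$ indicates a connection between two stretches whose lengths, mutual distance and distances from $x$ are all $\asymp R$.

In the second case, one leads the open arms to the two stretches, and closes the dual arms into a circuit around one of them.

By Proposition 4.2, the ratio $\mathbb E\partial_Jf/\mathbb E\partial_{J(0)}f$ has a limit $a_G(J)\in[0,\infty)$ as $R\to\infty$. The limit is the same for all these choices of $f$. We call it the *amplitude* of $J$, and regard $a_G$ as defined up to a positive constant.

By (4.3), $a_G(J(x))>0$. Letting $R'\to\infty$ in (4.1) gives, for $J\subset B(x,r)$ and $f$ external to $B(x,R)$,
$$\Bigl|\mathbb E\partial_Jf-\frac{a_G(J)}{a_G(J(x))}\,\mathbb E\partial_{J(x)}f\Bigr|\le C(r/R)^c\pi_4(r_J,R). \tag{4.4}$$

Similarly, for a vertex $v$ and an open stretch $J\ni v$ of diameter $r$, there is a one-arm amplitude $b_G(J,v)\asymp1/\pi_1(r)$. For one-arm observables of $B(v,R)$ it satisfies
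$$|\mathbb Eh(J)-b_G(J,v)\,\mathbb Eh(v)|\le C(r/R)^c\pi_1(r,R). \tag{4.5}$$

## 5 Proof of Theorem 3.1: The star–triangle transformation

### 5.1 Outline of proof

We first show that the amplitudes along a track depend on that track alone. Two applications of this fact move any two adjacent edges into a square lattice of period two. There, a sum rule determines the ratio of their amplitudes.

### 5.2 Invariance of amplitudes

A star–triangle transformation retiles a hexagon made of three rhombi. It preserves the law of the connections between all vertices other than the centre of the hexagon [9, §5].

We use two facts about tilings. A finite simply connected patch of a rhombic tiling can be completed by rhombi to a convex polygon [21, §4]. Any two rhombic tilings of a simple polygon are related by star–triangle transformations [12].

For a track $T$ of $G\in\mathcal G$, let $G_T$ be the isoradial square lattice whose rows are translates of $T$, with $T$ as one of its rows. The next lemma is a half-plane form of $Z$-invariance; compare [1], [9, Lemma 7.1] and [10, §2].

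**Lemma 5.1.** *Consider the partition of the primal vertices of a border of $T$ given by open connections in the half-plane beyond that border. Its law is the same in $G$ as in $G_T$.*

*Proof.* Rotate so that the common sides of the rhombi of $T$ equal the vertical unit vector $\tau$, and consider the upper border. Complete a patch containing $B(0,R)$ to a convex polygon. The track $T$ extends across this polygon. Let $D$ be the part above it.

The region $D$ is bounded by a lower path $\ell$, an upper path $\ell'$, and possibly two vertical segments. Both $\ell$ and $\ell'$ are graphs over the horizontal axis. For even $n\ge R$, the polygon between $\ell$ and $\ell'+n\tau$ has two tilings:

- the region $D$, with $n$ rows of rhombi stacked on $\ell'$;
- $n$ rows stacked on $\ell$, followed by $D+n\tau$.

These tilings give the same law to the connections between vertices of $\ell$. Within distance $cR$ of the origin, the first agrees with $G$ and the second with $G_T$.

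By (K1), applied in each graph, a fixed finite set is joined to distance $cR$ with probability tending to $0$. Let $R\to\infty$. ∎

**Lemma 5.2.** *Let $G,G'\in\mathcal G$ have in common a strip consisting of one track, or of two adjacent disjoint tracks. Then $a_G$ and $a_{G'}$ are proportional, with a positive constant, on the finite subsets of the strip. The one-arm amplitudes of its stretches are equal.*

*Proof.* By Lemma 5.1, the partitions induced on the two sides of the strip have the same law in $G$ as in $G'$. They are independent of one another and of the strip.

Let $f$ indicate a connection between two distant stretches of the strip, as in (4.3). Then $\mathbb E\partial_Jf$ is the same in both graphs, for each $J$ in the strip. Apply (4.3) and (4.4) in each graph, and let $R\to\infty$. For one-arm amplitudes, use the event that the source is joined to one distant stretch. ∎

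### 5.3 The sum rule

**Lemma 5.3.** *Let $H$ be an isoradial square lattice whose rows have a common transverse direction, and whose columns alternate between two transverse directions. If $e,e'$ are adjacent in a row, then $\kappa_ea_H(e)=\kappa_{e'}a_H(e')$.*

*Proof.* Let $T$ be the row of $e$ and $e'$. Its edges are the translates $e_n,e'_n$, $n\in\mathbb Z$, of $e,e'$ by the period. Let $T'$ be the row lying $R$ levels below $T$. Let $f$ indicate a connection between two stretches of $T'$ below $e$, of length $R$ and at mutual distance $R$.

Now vary the transverse angle of $T$ alone. By Lemma 5.1 applied to $T'$, the value of $\mathbb Ef$ does not change. Primal and dual vertices alternate along the border of $T$, so $\theta_{e_n}$ and $\theta_{e'_n}$ change at equal and opposite rates. Russo's formula and (1.2) give
$$\sum_n\bigl(\kappa_e\,\mathbb E\partial_{e_n}f-\kappa_{e'}\,\mathbb E\partial_{e'_n}f\bigr)=0. \tag{5.1}$$

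To justify the differentiation, first restrict connections to a large box. The derivatives converge uniformly as the box grows. Indeed $\sum_n\pi_4(n)<\infty$, and the edges near the boundary of the box matter only if a long arm leaves the two stretches.

Let $x_n=x_{e_n}$. The function $f$ is external to a disc about $x_n$ of radius $d_n\asymp R+|n|$. By (4.4) and periodicity, the left side of (5.1) equals
$$\frac{\kappa_ea_H(e)-\kappa_{e'}a_H(e')}{a_H(J(x_0))}\sum_n\mathbb E\partial_{J(x_n)}f+O\Bigl(\sum_nd_n^{-c}\pi_4(d_n)\Bigr).$$

By (K4), the error is $O(R^{1-c}\pi_4(R))$. The terms of the main sum are non-negative, and by (4.3) their total is at least $cR\pi_4(R)$. Let $R\to\infty$. ∎

*Proof of Theorem 3.1.* Let $e,e'$ be adjacent rhombi of $G$, lying on a track $T$. Apply Lemma 5.2 to pass from $G$ to $G_T$. Apply it again, to the two columns through $e$ and $e'$, to pass to the lattice formed by repeating these columns. Lemma 5.3 now gives $\kappa_ea_G(e)=\kappa_{e'}a_G(e')$. Any two rhombi are linked by a chain of adjacent ones, so $\kappa_ea_G(e)$ is constant.

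Changing the edges of $J(x)$ one at a time gives
$$\mathbb E\partial_{J(x)}f\le C\sum_{e\in J(x)}\mathbb E\partial_ef$$
for increasing $f$. Hence the constant is positive, and $a_G(e)\asymp a_G(J(x_e))$. From now on we normalise by $a_G(e)=1/\kappa_e$.

Apply (4.1) with $J'=\{e\}$ and with $f'$ the crossing of a large square, and let $R'\to\infty$. For $e,J\subset B(x,r)$ and $f$ external to $B(x,R)$, we obtain
$$\bigl|\mathbb E\partial_Jf-a_G(J)\,\kappa_e\,\mathbb E\partial_ef\bigr|\le C(r/R)^c\pi_4(r_J,R). \tag{5.2}$$
The choice $J=\{e'\}$ proves the theorem. Together with (4.3), it also shows that $e$ is pivotal for a square of side $4R$ centred at $x_e$ with probability $\asymp\pi_4(R)$, for large $R$. ∎

## 6 Expansion about the critical point

For a finite set $S$ of edges, let $D_S=\prod_{e\in S}\partial_e$. If $z$ has finite support, then multilinearity gives
$$\mathbb E^zf=\sum_S\Bigl(\prod_{e\in S}z_e\Bigr)\mathbb ED_Sf. \tag{6.1}$$
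We bound the coefficients using disjoint annuli, an idea taken from the study of the Fourier spectrum in [4].

**Lemma 6.1.** *Let $\mathcal E$ be a set of edges in a disc of radius $\rho$. Let $f$ be external to $B(x_e,d\rho)$ for each $e\in\mathcal E$. Then, with constants depending also on $d$,*
$$\sum_{S\subset\mathcal E,\ |S|=k}|\mathbb ED_Sf|\le\bigl(Ck^{-c}N(\rho)\bigr)^k. \tag{6.2}$$
*The sets $S$ containing two edges within distance $\eta\rho$ contribute at most $C_k\eta^cN(\rho)^k$.*

*Both bounds hold with an extra factor $\pi_4(\rho)$ if $f$ is replaced by $\partial_{e_0}f$, for $e_0\in\mathcal E$. They hold with an extra factor $\pi_1(\rho)$ if $f$ indicates that a vertex $v$ of the disc is joined to a curve at distance at least $d\rho$ from $\mathcal E\cup\{v\}$. In these two cases, $e_0$ or $v$ counts as a point of $S$ in the statement about close pairs.*

*Proof.* Identify edges with their midpoints, and choose $j_1$ with $d\rho/32<2^{j_1}\le d\rho/16$. Start from $S_j=S$ for $2^j$ below the minimal spacing of midpoints. For $j\le j_1$, let $S_j$ be a maximal $2^j$-separated subset of $S_{j-1}$. Every point of $S$ is within $2^{j+1}$ of $S_j$. Let $j(y)$ be the last level $j\le j_1$ at which $y\in S_j$.

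Call $y\in S_j$ *isolated at level $j$* if no other point of $S_j$ lies within $32\cdot2^j$ of it. In that case, consider the annulus about $y$ with radii $4\cdot2^j$ and $8\cdot2^j$. Each point of $S$ is either within $2\cdot2^j$ of $y$, or at distance at least $30\cdot2^j$ from it. So the annulus avoids $S$.

These annuli have disjoint interiors. Indeed, let $y'\ne y$ be isolated at a level $i\le j$. If $|y-y'|\ge30\cdot2^j$, there is nothing to prove. Otherwise $32\cdot2^i<|y-y'|\le2\cdot2^j$, and the annulus of $y'$ lies inside the hole of that of $y$.

There are only $O(k)$ pairs $(y,j)$ with $y\in S_j$ not isolated. For if two points of $S_j$ are within $32\cdot2^j$, and $j\le j_1-6$, then one of them has its last level in $[j,j+5]$. By packing, each point is responsible in this way for boundedly many pairs.

For each $y$, merge the annuli of consecutive isolated levels. Shrink the resulting $O(k)$ annuli slightly, so that they use disjoint edge-sets. If $D_Sf\ne0$, each of them has four arms. Since $|D_Sf|\le2^k$, (K2) and (K4) give
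$$|\mathbb ED_Sf|\le C^k\prod_{y\in S}\pi_4(2^{j(y)}).$$

We now sum over $S$. Each $y$ with $j(y)<j_1$ has a parent in $S_{j(y)+1}$ within distance $2^{j(y)+1}$. Attach the remaining points to a common root. There are at most $4^k$ shapes for the resulting tree. Given its parent and its level $j$, a point has at most $C4^j$ possible positions. It therefore contributes at most
$$CN(2^j)\le CN(\rho)\,2^{-c(j_1-j)}.$$

Summing over levels gives $(CN(\rho))^k$. At most $C4^m$ points have $j(y)\ge j_1-m$. Taking $4^m\asymp k$, so that this is at most $k/2$, produces the further factor $k^{-ck}$. If two points are within $\eta\rho$, one of them has $2^{j(y)}\le\eta\rho$, and this produces the factor $\eta^c$.

For the two variants, add $e_0$ or $v$ to $S$, and keep it in every $S_j$. Its annuli have four arms or one arm respectively, and its position is not summed over. ∎

The expansion does not control edges near the boundary of a quad. For these we use the following lemma.

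**Lemma 6.2.** *Let two product measures satisfy the hypothesis of* (K5). *Suppose they agree on the edges of $\rho Q$ at distance at least $\eta\rho$ from its boundary. Then their probabilities of crossing $\rho Q$ differ by $o_\eta(1)$.*

*Proof.* Couple them to agree on those edges. Let $Q^-$ be obtained from $\rho Q$ by moving the marked sides out, and the other sides in, by $2\eta\rho$. Let $Q^+$ be obtained by the opposite moves.

An open crossing of $Q^-$ in one configuration would meet any dual path blocking $Q^+$ in the other, at an edge where the configurations agree. So the first event excludes the second. Apply (K5) to both measures. ∎

**Proposition 6.3.** *There exist $\lambda_0,t_0>0$ such that the following hold if $|z_e|\le t\le t_0$ and $tN(\rho)\le\lambda_0$.*

(a) *The measure $\mathbb P^z$ and its dual have the box-crossing property, uniformly at scales up to $\rho$.*

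(b) $\mathbb P^z(v\leftrightarrow\partial B(v,\rho))\asymp\pi_1(\rho)$.

(c) *For large $\rho$, the four interfaces leaving the rhombus of an edge $e$ all reach $\partial B(x_e,\rho/2)$ with $\mathbb P^z$-probability at least $c\pi_4(\rho)$.*

*Proof.* (a) We show by induction on the scale that the constant $\delta/2$ is valid for all such $z$, with $\delta$ as in (K1). Bounded scales are covered by the choice of $t_0$.

Suppose the claim holds up to scale $\rho/2$. By Harris–FKG it holds up to scale $4\rho$, with a smaller constant depending only on $\delta$. By Lemma 6.2, there is $\eta=\eta(\delta)$ such that setting $z=0$ within $\eta\rho$ of the boundary of a rectangle changes its crossing probability by at most $\delta/4$. By (6.1) and (6.2), the remaining perturbation changes it by at most $C(\eta)\lambda_0$, which is at most $\delta/4$ for small $\lambda_0$.

(b) Set $z=0$ outside $B(v,\rho)$. By Lemma 6.1, the probability of $v\leftrightarrow\partial B(v,2\rho)$ differs from its critical value by at most $C\lambda_0\pi_1(\rho)$. It is therefore $\asymp\pi_1(\rho)$. By (a) and Harris–FKG, it is also comparable to the probability in the statement.

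(c) Set $z=0$ outside $B(x_e,\rho)$. In the same way, $e$ remains pivotal for the square of side $4\rho$ about $x_e$ with probability at least $c\pi_4(\rho)$. This implies the stated event, whose probability is unaffected by the truncation. ∎

By Harris–FKG, parts (a) and (b) extend to $\rho\le KL(t)$, with constants depending on $K$.

## 7 Proof of Theorem 3.2: Near-critical exponents

### 7.1 Outline of proof

It remains to show that the model is far from critical above scale $L(t)$. On a graph without symmetries, the failure of a dual crossing in one place says nothing about other places or directions. We therefore give an argument for each rectangle separately, which uses dual crossings only below the correlation length.

**Proposition 7.1.** *For $\zeta>0$ there exists $K$ such that, for small $t$, every rectangle with sides $KL(t)$ and $2KL(t)$ is crossed the long way with $\mathbb P^t$-probability at least $1-\zeta$. The same holds for dual crossings under $\mathbb P^{-t}$.*

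### 7.2 From pivotal boxes to pivotal edges

The next lemma is a strong separation statement, of the kind found in [2], [5, App. A] and [7]. Call an edge-set $b$ pivotal for $Q$ if $\partial_bf=1$, where $f$ indicates the crossing of $Q$.

**Lemma 7.2.** *Let $0\le s\le t_0$, and let $r$ be large with $sN(8r)\le\lambda_0$. Let $b$ be a set of edges in a square of side $r$, let $e\in b$, and let $Q$ be a rectangle containing $B(x_e,8r)$. Then*
$$\mathbb P^s(e\text{ is pivotal for }Q)\ge c\,\pi_4(r)\bigl[\mathbb P^s(b\text{ is pivotal for }Q)-r^{-3}\bigr].$$

*Proof.* Declare the marked sides of $Q$ open and the other sides dual-open. Four interfaces then start from the corners. If $b$ is pivotal, all four reach $B(x_e,2r)$.

Put $r_j=(4-2^{1-j})r$. Let $w_j$ be the probability that all four reach radius $r_j$. Let $u_j$ be the probability that they do so with tips $\eta2^{-j}r$-separated. By Lemma 4.1(a),
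$$w_j\le u_j+q\,w_{j+1},\qquad q=C\eta^c,$$
as long as $\eta2^{-j}r$ exceeds a constant. For small $\eta$ and large $r$, iteration gives
$$w_0\le\sum_jq^ju_j+r^{-3}.$$

Apply the same argument to the four interfaces leaving $e$, at the radii $(1+2^{-i})r/4$. Let $v_i$ be the corresponding probabilities of separated tips. By Proposition 6.3(c) and (K4), $\sum_iq^iv_i\ge c\pi_4(r)$.

By Lemma 4.1(b),
$$\mathbb P^s(e\text{ is pivotal})\ge c(\eta)\,2^{-C(i+j)}u_jv_i,$$
where $C$ does not depend on $\eta$. Fix $\eta$ so that $q\le2^{-C-1}$, and sum over $i$ and $j$. ∎

### 7.3 Conclusion

*Proof of Proposition 7.1.* Let $Q=[0,2\rho]\times[0,\rho]$ with $\rho=KL(t)$, and let $f$ indicate its horizontal crossing. Suppose that $\mathbb E^tf\le1-\zeta$. The same bound then holds for all $s\in[0,t]$.

Let $Q'$ be $Q$ with a boundary layer of width $\eta\rho$ removed. Let $g$ be the conditional $\mathbb P^s$-probability of a crossing, given the edges outside $Q'$. We claim that $\eta$ and $c(\zeta)>0$ can be chosen so that $g\ge c(\zeta)$ with probability at least $1-\zeta/2$.

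Take of order $1/\eta$ disjoint horizontal bands of height $\eta\rho$. At either end of a band, consider the event that the last $2\eta\rho$ of the band is crossed horizontally, and the inner half of this piece is crossed vertically. By (K1) and monotonicity, it has probability at least $c$. So its conditional probability is at least $c/2$, with probability at least $c/2$.

These events are independent for different ends and different bands. For small $\eta$, with probability at least $1-\zeta/2$, some band is favourable at both ends. Harris–FKG within $Q'$ then gives $g\ge c(\zeta)$, as claimed.

It follows that $\mathbb E^s[g(1-g)]\ge c'(\zeta)>0$. Partition $Q'$ into pieces $b$ by a grid of mesh $r$. By the Efron–Stein inequality,
$$\sum_b\mathbb P^s(b\text{ is pivotal})\ge c'(\zeta).$$

Take $r=c_0L(s)$, with $c_0$ small enough for Lemma 7.2, so that $N(r)\ge c/s$. We may adjust the grid so that each piece has at least $cr^2$ edges. Let $s_0$ be such that $r\le\eta\rho/20$ for $s\ge s_0$. By (K4), we can choose $s_0$ so that $t/s_0\to\infty$ as $K\to\infty$, uniformly in $t$.

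For $s\in[s_0,t]$, Russo's formula and Lemma 7.2 give
$$\frac d{ds}\mathbb E^sf\ge\frac cs\bigl[c'(\zeta)-C(\rho/r)^2r^{-3}\bigr].$$
For fixed $K$, the last term vanishes as $t\to0$. Integrating, we get $1\ge c''(\zeta)\log(t/s_0)$, which is false for large $K$. The statement for $\mathbb P^{-t}$ follows by duality. ∎

*Proof of Theorem 3.2.* Fix $\zeta$ small in Proposition 7.1, and apply the usual block argument. Under $\mathbb P^t$, there is an infinite cluster, and dual clusters have exponential tails on the scale $L$. Under $\mathbb P^{-t}$, open clusters have such tails.

Part (a) follows from Proposition 6.3(b) and Harris–FKG.

For the upper bound in (c), the event requires an arm from $v$ to distance $L$. It also requires an independent event of probability at most $Ce^{-cn/L}$. This is a long open path under $\mathbb P^{-t}$, and a long dual path surrounding the cluster under $\mathbb P^t$.

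For the lower bound, prolong the arm through $O(n/L)$ boxes of size $L$. Then surround it by a dual circuit, built from $O(n/L)$ further boxes disjoint from these.

For (b), Proposition 6.3 shows that a vertex at distance $n\le L$ lies in a finite $C_v$ with probability $\asymp\pi_1(n)^2$. For $n\ge L$, the argument for (c) gives the upper bound $C\pi_1(L)^2e^{-cn/L}$. Sum over vertices, using (K4). ∎

## 8 Proofs of Theorems 3.3 and 3.4: Scaling limits

### 8.1 Outline of proof

By Section 6, it suffices to compare the coefficients in (6.1), for fixed $k$ and well-separated edges. By (5.2), each edge may be replaced by a short macroscopic stretch, and (K6) applies to the events that result. The price of the replacement is the amplitude of the stretch. We show that this is asymptotically the same on all periodic graphs.

In this section, constants may depend on the periodic graphs concerned. Every track of a periodic graph is periodic, and so lies within bounded distance of a line.

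### 8.2 Amplitudes of long stretches

**Lemma 8.1.** *Let $G,G'$ be periodic. Fix finitely many quads, and finitely many disjoint line segments avoiding their boundaries. In each graph, take stretches within $o(L)$ of the segments scaled by $L$. Force each stretch open or closed, in the same way in both graphs.*

*Then the probabilities that all the scaled quads are crossed differ by $o(1)$. The same holds for the event that a given open stretch is joined to the boundary of a scaled square.*

*Proof.* This is the standard passage from loops to crossing events; see [5, §2.3] and [3]. Cut the loops where they meet the boundary of the quad or a stretch. A short arc with adjacent endpoints can be deleted without altering the connections among the other arcs. The event is therefore determined by the arrangement and orientations of the macroscopic arcs and loops.

On a periodic graph with the box-crossing property, the half-plane three-arm exponent equals $2$. The counting proof in [15, Thm 24] uses only box-crossings and translations. Apply a union bound along the polygonal curves, and the one-arm bound at their corners and ends.

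This gives two properties with high probability. A macroscopic interface that comes very near one of the curves crosses it nearby. Also, distinct macroscopic arcs have separated endpoints. Under the coupling (K6), the two arrangements therefore agree with probability tending to $1$. ∎

**Lemma 8.2.** *Let $J,J'$ be stretches of diameter $r+O(1)$, on fixed tracks of periodic graphs $G,G'$. Then $a_G(J)\asymp1/\pi_4(r)$, and $a_G(J)/a_{G'}(J')\to1$ as $r\to\infty$.*

*If the stretches are centred at fixed vertices $v,v'$, then also $b_G(J,v)/b_{G'}(J',v')\to1$.*

*Proof.* By (K3), four arms may be led to $J$ at constant cost, with the open arms arriving at its middle from opposite sides and the dual arms near its ends. So $\mathbb E\partial_Jf\asymp\pi_4(r,R)$ when $f$ is the crossing of a concentric square of side $R\ge4r$. This proves the first claim.

Suppose next that $G=G'$. By periodicity, we may centre both stretches within $O(1)$ of the origin. There is a reflection that exchanges the two approximating segments. Let $f$ be the crossing of a square of side $Kr$, chosen so that the crossing event is invariant under this reflection.

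Apply Lemma 8.1 to $G$ and its mirror image. It gives $\mathbb E\partial_Jf-\mathbb E\partial_{J'}f\to0$. By (5.2),
$$\limsup_{r\to\infty}\Bigl|\frac{a_G(J)}{a_G(J')}-1\Bigr|\le CK^{-c},$$
and $K$ is arbitrary. Thus any two tracks of one periodic graph have asymptotically equal amplitudes.

On the other hand, by Lemma 5.2 and our normalisation, the amplitude of a stretch is the same in all graphs containing its track. We can now link any periodic track $T$ to a track of $\square$.

1. The lattice $G_T$ is periodic. It contains $T$, and also a straight column $T'$ of congruent rhombi.
2. The lattice whose columns alternate between copies of $T'$ and columns of squares is periodic. It contains $T'$, and also a track of squares.

This proves the claim for $a$. For $b$, use (4.5) and the event that the stretch is joined to the boundary of the square. In each of the two steps, choose the new track to contain $v$. ∎

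### 8.3 Comparison of the coefficients

Let $f$ indicate that the quads $LQ_i$ are all crossed. Define
$$F_G(e_1,\dots,e_k)=\pi_4(L)^{-k}\Bigl(\prod_i\kappa_{e_i}\Bigr)\,\mathbb E\,\partial_{e_1}\cdots\partial_{e_k}f.$$
The $k$th term of (6.1) is $1/k!$ times the integral of $F_G$ against $m_L[z]^{\otimes k}$, over distinct edges.

Call the edges *$d$-separated* if they are at distance at least $dL$ from one another and from the boundaries of the quads. On such tuples, $F_G$ is bounded by a constant $C(k,d)$.

**Proposition 8.3.** *On $d$-separated tuples, with $k$ and $d$ fixed, the following hold.*

(a) *For $G\in\mathcal G(\epsilon,I)$, moving each edge by at most $\eta L$ changes $F_G$ by $O(\eta^c)$.*

(b) *For periodic $G,G'$, if $x_{e_i}/L$ and $x_{e'_i}/L$ have the same limit for each $i$, then $F_G(e_1,\dots,e_k)-F_{G'}(e'_1,\dots,e'_k)\to0$.*

*Proof.* Condition on the edges outside $B(x_{e_i},dL/4)$. Up to a factor $2^k$, the derivative of $f$ in the other variables is external to this disc. It vanishes identically unless each of the other marked edges has four arms to distance $dL/4$. Applying (5.2) to one edge at a time proves (a).

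For (b), suppose first that $G$ and $G'$ have tracks with the same direction. Near each $e_i$, take a stretch $J_i$ of diameter $\eta L+O(1)$ in that direction. The same argument, with $a_G(J_i)\asymp1/\pi_4(\eta L)$, gives
$$F_G(e_1,\dots,e_k)=\frac{\mathbb E\,\partial_{J_1}\cdots\partial_{J_k}f}{\prod_i\pi_4(L)\,a_G(J_i)}+O(\eta^c). \tag{8.1}$$

For fixed $\eta$, the denominator is bounded away from $0$. By Lemma 8.2 it is asymptotically the same for $G$ and $G'$. The numerator is a signed sum of $2^k$ probabilities, and Lemma 8.1 applies to each. Let $L\to\infty$ and then $\eta\to0$.

In general, compare both graphs with a lattice of congruent rhombi whose rows are parallel to a track of $G$, and whose columns are parallel to a track of $G'$. ∎

*Proof of Theorem 3.3.* Consider first a single quad. Multiply $z$ and $z'$ by a continuous cut-off function that vanishes outside $LQ$ and near its boundary. By Proposition 6.3(a) and Lemma 6.2, this changes the two probabilities by an arbitrarily small amount.

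By Lemma 6.1, the $k$th term of (6.1) is at most $(C\lambda k^{-c})^k$ in absolute value. Tuples that are not $d$-separated contribute $O(d^c)$ to it, for small $d$.

On $d$-separated tuples, Proposition 8.3 shows that $F_G$ and $F_{G'}$ are uniformly close to a common bounded function, which is constant on small product boxes. The two charges have bounded densities on macroscopic scales, and their difference tends to $0$ vaguely. Hence the $k$th terms differ by $o(1)$. Dominated convergence gives the claim.

For several quads, the same argument applies once the perturbation has been cut off near all the boundaries. To justify this cut-off, let $z^\pm$ equal $\pm\lambda/N(L)$ within $\eta L$ of these boundaries, and $z$ elsewhere. By monotone coupling, the error is at most
$$\sum_i\bigl[\mathbb P^{z^+}(LQ_i\text{ is crossed})-\mathbb P^{z^-}(LQ_i\text{ is crossed})\bigr].$$
This tends to $0$ whenever $\eta\to0$ and $L\to\infty$, by case (a) for a single quad. ∎

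*Proof of Theorem 3.4.* Place $v$ at the origin, and let $L=L(t)$. Let $\psi$ be a continuous function with values in $[0,1]$, equal to $1$ on $\Lambda_K$ and to $0$ outside $\Lambda_{K+\eta}$. Put $z_e=t\psi(x_e/L)$, and let $f$ indicate $v\leftrightarrow\partial\Lambda_{(K+2\eta)L}$. We claim that
$$\bigl|\mathbb P^t(v\leftrightarrow\infty)-\mathbb E^zf\bigr|\le\pi_1(L)\bigl[Ce^{-cK}+o_\eta(1)\bigr], \tag{8.2}$$
where the last term is for fixed $K$.

Indeed, each of the two events agrees with $v\leftrightarrow\partial\Lambda_{KL/2}$ whenever $\Lambda_{KL/2}\setminus\Lambda_{KL/4}$ contains an open circuit joined to the relevant target. This condition may be checked without the edges of $\Lambda_{KL/4}$. By Proposition 7.1 and (K5), it fails with probability at most $Ce^{-cK}+o_\eta(1)$. Proposition 6.3(b) now gives (8.2).

The same bound holds on $\square$, with $\mu_Gt$ in place of $t$. By the definition of $\mu_G$, the charges of the two truncated perturbations differ by $o(1)$ vaguely.

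Expand $\mathbb E^zf/\pi_1(L)$ on both graphs, using the one-arm form of Lemma 6.1. In each coefficient, replace the edges by stretches as in (8.1). Also replace $v$ by an open stretch $J_0$ of diameter $\eta'L$ centred at $v$.

By (4.5), the last replacement divides the coefficient by $b_G(J_0,v)$, with an error $O(\eta'^c)$ after normalisation. By Lemma 8.2, this factor is asymptotically the same on the two graphs. The proofs of Proposition 8.3 and Theorem 3.3 therefore apply, and show that the two expansions differ by $o(1)$.

Let $t\to0$, then $\eta\to0$, and finally $K\to\infty$. We obtain
$$\mathbb P^t_G(v\leftrightarrow\infty)-\theta_\square(\tfrac12+\mu_Gt)=o(\pi_1(L)).$$
Both terms are $\asymp\pi_1(L)$ by Theorem 3.2(a), so their ratio tends to $1$. ∎
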